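\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\lst}{\mathrm{list}}

\title{Hypercontractivity for batches of queries, with application to
adaptive Bregman near neighbor lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cost of searching under a Bregman divergence grows with the asymmetry $\mu$ of the divergence. Abdullah and Venkatasubramanian gave a lower bound to this effect for non-adaptive data structures. They left open both the adaptive case and the consequences for Partial Match.

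We treat all randomized adaptive data structures and all approximation factors $c\ge1$. For $n$ points in dimension $d$, let $K=\min\{d,\lceil\frac{\mu c}{(c-1)^2}\ln n\rceil\}$. We show that deciding $c$-approximate near neighbor queries with $r$ probes takes $\Omega(nKe^{\Omega(K/r)})$ bits, provided that $d\ge C\ln n$ and that $K$ and the word size are at most $n^{1/100}$. On the Bregman cube both ends of this tradeoff are attained: $ne^{O(K)}$ bits suffice for one probe, and $O(nK)$ bits suffice when probes are free.

The result also improves the known bounds for classical problems. With linear space, Monte Carlo data structures need $\Omega(d)$ probes for Partial Match, and $\Omega(\log n)$ probes for constant factor Hamming near neighbor in dimension $\Theta(\log n)$.

The main tool is an inequality for a batch of random queries. It says that a short summary of the batch and the data cannot rule out a planted close pair.
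\end{abstract}

\section{Introduction}

The Kullback-Leibler divergence, the Itakura-Saito distance and the squared Euclidean distance are all Bregman divergences. Most members of this family are asymmetric, and the guarantees of approximation algorithms deteriorate with the largest ratio $\mu=D(x,y)/D(y,x)$.

Abdullah and Venkatasubramanian~\cite{AV} studied whether this is unavoidable for approximate nearest neighbor (ANN) search. Their main theorem states that a \emph{non-adaptive} data structure that returns a $c$-approximate nearest neighbor in $r$ probes needs space
\begin{equation}\label{eq:AV}
\Omega\Bigl(dn\exp\Bigl(\Omega\Bigl(\frac{\min\{d,\mu\log n\}}{cr}\Bigr)\Bigr)\Bigr).
\end{equation}
A non-adaptive structure cannot follow a pointer, so this bound does not apply to trees or graphs. It also comes without a matching upper bound. We therefore ask:
\begin{quote}
\emph{What does asymmetry cost an arbitrary data structure, and how does the cost depend on the approximation factor?}
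\end{quote}
The answer is expressed through the parameter
\[
K=\min\Bigl\{d,\ \Bigl\lceil\frac{\mu c}{(c-1)^2}\ln n\Bigr\rceil\Bigr\},
\]
where $K=d$ if $c=1$. An $(m,r,w)$ data structure has $m$ cells of $w$ bits and makes at most $r$ probes per query. Section~\ref{sec:cube} has the remaining definitions.

\begin{theorem}\label{thm:main}
There are absolute constants $C,\delta>0$ with the following property. Let $D$ be a uniform Bregman divergence with asymmetry $\mu\ge1$. Let $c\ge1$, $n\ge C$, $d\ge C\ln n$ and $K,w\le n^{1/100}$. Then for some radius $R$, every randomized adaptive $(m,r,w)$ data structure that decides $(c,R)$-near neighbor queries with error at most $1/3$ satisfies
\[
mw\ \ge\ \delta\,nK\,e^{\delta K/r}.
\]
This holds even if all points lie on the Bregman cube.
\end{theorem}

Besides allowing adaptivity and requiring only a one-bit answer, the theorem improves the exponent of \eqref{eq:AV}. We always have $K\ge\min\{d,\mu\ln n\}/c$. The gain is a factor of up to $c$ when $\mu$ is large, and of up to $\eps^{-2}$ when $c=1+\eps$. The leading factor is $K$ rather than $d$, which is necessary for the decision problem by the next theorem. In the model of~\cite{AV}, where a non-adaptive structure returns the point, we keep the factor $d$ as well (Theorem~\ref{thm:report}).

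\begin{theorem}\label{thm:upper}
On the Bregman cube, $(c,R)$-near neighbor queries can be decided with error at most $1/3$
\begin{enumerate}
\item[(a)] with one probe into a table of $ne^{O(K)}$ bits;
\item[(b)] with unrestricted access to a table of $O(nK)$ bits.
\end{enumerate}
\end{theorem}

So for a constant number of probes, and as long as $1<K<d$, the optimal space on the cube is $n^{1+\Theta(\mu c/(c-1)^2)}$. The same is true for the Kullback-Leibler divergence on a whole box $[\lambda,1]^d$ (Section~\ref{sec:upper}).

\paragraph{ANN and Partial Match.}
It was asked in~\cite{AV} whether the directed point of view could improve the lower bounds for Partial Match. It does.

\begin{corollary}\label{cor:pm}
Let $n\ge C$, $C\ln n\le d\le n^{1/100}$ and $w\le n^{1/100}$. Every randomized adaptive $(m,r,w)$ data structure for Partial Match with error at most $1/3$ has $mw\ge\delta\,nd\,e^{\delta d/r}$.
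\end{corollary}

With $O(nd)$ bits this gives $r=\Omega(d)$. The best earlier bound that we know for adaptive structures, even deterministic ones, is $\Omega(d/\log d)$~\cite{PT,WY}. Section~\ref{sec:compare} lists the consequences for the Hamming distance, which is the case $\mu=1$.

\subsection{Overview of our approach.}

We run nearly $n$ independent random queries against a random data set, and record which cells they touch and what those cells contain. If the data structure is too efficient, this record reveals only a small multiple of $K$ bits per query and per data point. We show that such a record cannot justify the answer ``no''. The proof has four components.

\begin{itemize}
\item \textbf{A low-degree approximation.} We split the likelihood ratio of a planted close pair by Fourier degree. The low-degree part has small norm, so it averages out over the data set. Hypercontractivity controls the rest (Section~\ref{sec:iso}).
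\item \textbf{Two gap instances.} For $K=O(\log n)$ we use a one-sided version of the asymmetric noise of~\cite{AV}. For larger $K$ we introduce a \emph{crossed} instance. In one half of the coordinates a sparse data point is tested against a dense query, and in the other half the roles are exchanged. The first half is responsible for the $K$ in the exponent, and the second for the $K$ in front (Section~\ref{sec:hard}).
\item \textbf{Shattering a batch.} In the crossed instance, a single pair can be tested cheaply by exchanging the sparse halves. We show that this stops working when both sides hold many points (Section~\ref{sec:batch}).
\item \textbf{An information-theoretic argument.} The inputs that produce a given record form a combinatorial rectangle, whether or not the probes are adaptive. Counting records gives the theorem (Section~\ref{sec:lower}).
\end{itemize}

\section{Related Work}

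Data structures for Bregman ANN in fixed dimension appear in~\cite{AMV,AAFM}. We know of no improvement to the high-dimensional lower bound of~\cite{AV}.

For Monte Carlo search in Hamming space, Andoni, Indyk and P\u{a}tra\c{s}cu~\cite{AIP} proved a space bound of $n^{\Omega(1/(\eps^2r))}$ for $c=1+\eps$. Panigrahy, Talwar and Wieder~\cite{PTW08,PTW10} proved $n^{1+\Omega(1/(cr))}$. The framework of~\cite{PTW10} is the closest to ours, since it handles adaptive structures on general bipartite graphs. It gives the two inequalities $(mwr^4/n)^{2r}\ge\Phi(1/m)$ and $m^rw/n\ge\Phi(1/m^r)$, where $\Phi(\beta)\le1/\beta$ is the robust expansion of sets of measure $\beta$. At near-linear space the first cannot certify more than $O(\log n/\log\log n)$ probes. The second recovers the bound of~\cite{AIP}, which becomes trivial at $r\approx\eps^{-2}$. Sharp exponents for one and two probes were found in~\cite{ALRW}. Indyk and Wagner~\cite{IW} showed that Euclidean $(1+\eps)$-ANN with polynomially small error needs $\Omega(\eps^{-2}n\log n)$ bits.

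For Partial Match, P\u{a}tra\c{s}cu~\cite{P} proved a space bound of $2^{\Omega(d/r)}$. P\u{a}tra\c{s}cu and Thorup~\cite{PT} obtained bounds of the form $r=\Omega(d/\log\frac{mw}{n})$ for search that is either exact or deterministic. Wang and Yin~\cite{WY} reached $\Omega(d/\log\frac{mw}{nd})$ for deterministic ANN, but only $\Omega(d/\log\frac{mw}{n})$ for Partial Match. Yin~\cite{Y} extended the ANN bound to Las Vegas structures. Bounds of this last form, known earlier for polynomial evaluation~\cite{L}, are the highest available at linear space for any explicit static problem; see~\cite{GGKS} for a recent account.

Several of our ingredients are borrowed. Running many queries at once is the idea of~\cite{PT}, and naming all their cells in a single step is the idea of~\cite{WY}. In those papers each query has its own subproblem, whereas all our queries address the same data. Truncating a likelihood ratio by degree is standard in hypothesis testing~\cite{KWB}. Lemma~\ref{lem:sample} uses Maurey's sampling argument~\cite{Pi}. The upper bounds use the coupling behind the Poisson matching lemma~\cite{LA}; see also~\cite{BR}. For $\mu=1$, space bounds of the form in Theorem~\ref{thm:upper}(a) are known~\cite{IM,KOR,ALRW}.

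\section{Bregman Divergences And The Bregman Cube}\label{sec:cube}

A strictly convex differentiable function $\phi$ on an interval defines $D_\phi(a,b)=\phi(a)-\phi(b)-\phi'(b)(a-b)$. Summing over $d$ coordinates gives a \emph{uniform} Bregman divergence. We say that it has \emph{asymmetry} $\mu$ if $D_\phi(a,b)=\mu D_\phi(b,a)$ for some $a\ne b$. The lower bounds hold for every such $\mu\ge1$, and are strongest for the largest.

\paragraph{The Bregman cube.}
Following~\cite{AV}, scale so that $D_\phi(b,a)=1$ and restrict to $\{a,b\}^d$. Write $0$ for $a$ and $1$ for $b$, and identify a point with its set of ones. Then
\[
D(q,p)=\mu\,|p\setminus q|+|q\setminus p|.
\]
The query is always the first argument. This choice does not matter on the cube, because complementation gives $D(q,p)=D(\bar p,\bar q)$. A cube of smaller dimension embeds by padding with zeros.

\paragraph{The model.}
A data set of at most $n$ points is stored in a table $T$. A \emph{$(c,R)$-near neighbor} query $q$ must be answered ``yes'' if some data point $p$ has $D(q,p)\le R$, and ``no'' if all have $D(q,p)>cR$. A structure that returns a $c$-approximate nearest neighbor solves this problem for every $R$. Each probe may depend on the cells already read. Preprocessing and queries share free random bits. The error is taken over these bits, for each fixed data set and query.

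Throughout, $n$ exceeds a sufficiently large absolute constant. We make no attempt to optimize constants.

\section{Preliminaries of Fourier analysis and information}

\subsection{Fourier weights and hypercontractivity.}
All norms are taken with respect to probability measures. For $f:\{\pm1\}^N\to\mathbb R$ under the uniform measure, let $W_l(f)=\sum_{|S|=l}\hat f(S)^2$. We use two forms of the Bonami-Beckner inequality~\cite[Chapter 9]{OD}.

\begin{theorem}\label{thm:bb}
For $0<\lambda\le1$ we have $\sum_l\lambda^lW_l(f)\le\|f\|_{1+\lambda}^2$. If $f$ has degree at most $J$, then $\|f\|_4\le3^{J/2}\|f\|_2$.
\end{theorem}

Call a function $h$ on a probability space \emph{$\Delta$-flat} if $0\le h\le e^\Delta$ and $\E h\le1$. Then $\E h^{1+\lambda}\le e^{\lambda\Delta}$. In particular $\|h\|_2^2\le e^\Delta$, and on the uniform cube
\begin{equation}\label{eq:level}
\sum_l\lambda^lW_l(h)\le e^{2\lambda\Delta}\qquad(0<\lambda\le1).
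\end{equation}

\subsection{Information.}
Entropy and information are in nats unless stated otherwise. Besides Fano's inequality we use three standard facts.
\begin{enumerate}
\item[(I1)] If $X_1,\dots,X_s$ are independent, then $\sum_iI(X_i;Y)\le I(X_1,\dots,X_s;Y)$.
\item[(I2)] (Pinsker) The law of $(X,Y)$ is within total variation distance $\sqrt{I(X;Y)/2}$ of the product of its marginals.
\item[(I3)] If $\omega\sim P$ and $Z=\ln(P(\omega)/Q(\omega))$, then $\Pr[Z>t]\le(\E Z+1)/t$ for $t>0$.
\end{enumerate}
The last is Markov's inequality for the positive part of $Z$. The negative part has mean at most $\max_x x\ln(1/x)<1$.

\section{Isoperimetry in the directed hypercube}\label{sec:iso}

An \emph{instance} consists of independent random variables $p$ and $q$ with finite ranges, and a kernel $L(p,q)\ge0$ whose mean over either argument is $1$ for every value of the other. A \emph{planted} pair is one with density $L$ with respect to the independent pair. Its marginals are unchanged. Unless stated otherwise, expectations refer to independent variables.

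We define two instances. Each comes with a number $\Delta$ and a signed kernel $L_0$ that has the following properties.
\begin{enumerate}
\item[(P1)] $\E_pL_0(p,q)=1$ for every $q$.
\item[(P2)] $\|L_0\|_4\le n^{0.001}$.
\item[(P3)] The operator $f\mapsto\E_q[L_0(\cdot,q)f(q)]$ has norm at most $1$ between the $L^2$ spaces.
\end{enumerate}
Fix
\[
\gamma=10^{-5},\qquad J=\lfloor\gamma\ln n\rfloor,\qquad\theta=e^{-2-2/\gamma},\qquad B_0=\lceil1/\theta\rceil.
\]

\subsection{The asymmetric noise operator.}
The \emph{directed instance} has a parameter $0<\eps\le1/5$. Let $N=\lceil100\ln n\rceil$, and let $p$ be uniform in $\{0,1\}^N$. The planted $q$ is obtained by turning each $0$ of $p$ into a $1$ independently with probability $\eps$. The marginal of $q$ is then $\frac{1+\eps}2$-biased.

The correlation of corresponding bits is $\rho=\sqrt{(1-\eps)/(1+\eps)}\le e^{-\eps}$. Let $\chi_t(p)$ and $\chi'_t(q)$ be the $t$-th bits, normalized to mean $0$ and variance $1$, and write $\chi_S,\chi'_S$ for their products over $S$. Then
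\[
L(p,q)=\prod_{t=1}^N\bigl(1+\rho\chi_t(p)\chi'_t(q)\bigr)=\sum_S\rho^{|S|}\chi_S(p)\chi'_S(q).
\]
This is the identity of Ahlberg et al.~\cite{ABGM} on which~\cite{AV} is built. Let $L_0$ be the sum of the terms with $|S|\le J$, and let $\Delta=\frac12\gamma\eps\ln n$.

\begin{lemma}\label{lem:directed}
The directed instance satisfies (P1)--(P3). If $g$ and $h$ are $\Delta$-flat, then
\[
\bigl|\E[g(p)h(q)(L-L_0)(p,q)]\bigr|\le e^{-\Delta}.
\]
\end{lemma}
\begin{proof}
The families $\chi_S$ and $\chi'_S$ are orthonormal, which gives (P1) and (P3). Each factor of $L$ takes the values $0$, $2$, $\frac2{1+\eps}$ and $\frac{2\eps}{1+\eps}$, so $|\rho\chi_t\chi'_t|\le1$. Hence
\[
|L_0|\le(eN/J)^J\le(101e/\gamma)^{\gamma\ln n}\le n^{0.001}.
\]
By Cauchy-Schwarz and Parseval, the expectation in the statement has absolute value at most $\rho^{J+1}\|g\|_2\|h\|_2\le e^{-2\Delta}e^{\Delta}$.
\end{proof}

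\subsection{The crossed operator.}
The \emph{crossed instance} has parameters $0<\eps\le1$ and an integer $B\ge B_0$. Put
\[
k=\lceil1.15\,\eps^{-2}\ln n\rceil,\qquad N=kB,\qquad\Delta=\theta N,
\]
and assume that $N\le n^{0.01}$. Note that $k\le\Delta$.

An \emph{array} is an element $y\in\{\pm1\}^{k\times B}$. A \emph{pattern} $u=(\pi,\sigma)\in[B]^k\times\{\pm1\}^k$ chooses a column and a sign in each row. The vector $u\circ y=(\sigma_ty_{t,\pi_t})_{t\le k}$ records where the two agree. It is uniform in $\{\pm1\}^k$ whenever one of $u,y$ is uniform and the other is fixed.

Let $G$ be the indicator of $\{v\in\{\pm1\}^k:\sum_tv_t\ge\eps k\}$, scaled to have mean $1$. Let $G_0$ be its part of degree at most $J$, and let $G_1=G-G_0$. Take independent uniform patterns $u,z$ and arrays $x,y$, and set
\[
p=(u,x),\qquad q=(y,z),\qquad L=G(u\circ y)\,G(z\circ x),\qquad L_0=G_0(u\circ y)\,G_0(z\circ x).
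\]
For a function $F$ on $\{\pm1\}^k$ and a function $h$ on arrays, write $(F\star h)(u)=\E_y[F(u\circ y)h(y)]$.

\begin{lemma}\label{lem:crossed}
The crossed instance satisfies (P1)--(P3). Moreover $\|G_0\|_4^2\le n^{0.001}$ and $\|G_1\|_2^2\le n^{0.81}$, and every $\Delta$-flat $h$ has $\|G_1\star h\|_2\le n^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\nu=\lfloor(1-\eps)k/2\rfloor$ and $\eps'=1-2\nu/k$. Then $\eps\le\eps'\le\eps+2/k$, so $\eps'^2k\le1.15\ln n+9$. The binary entropy in bits satisfies $H_2(\frac{1-\eps'}2)\ge1-\eps'^2$. The support of $G$ therefore has measure at least $2^{-k}\binom k\nu\ge2^{-\eps'^2k}/(k+1)$. Since $1.15\ln2<0.798$ and $k\le n^{0.01}$,
\[
\|G_1\|_2^2\le\|G\|_2^2=\max G\le n^{0.81}.
\]
In particular $G$ is $(\ln n)$-flat. Theorem~\ref{thm:bb} and \eqref{eq:level} with $\lambda=\gamma$ give
\[
\|L_0\|_4=\|G_0\|_4^2\le3^J\gamma^{-J}n^{2\gamma}\le(3e^2/\gamma)^{\gamma\ln n}\le n^{0.001}.
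\]
This is (P2), and (P1) follows from $\E G_0=1$.

Expanding $F$ in characters gives
\[
(F\star h)(\pi,\sigma)=\sum_{S\subseteq[k]}\hat F(S)\,\hat h\bigl(\{(t,\pi_t):t\in S\}\bigr)\prod_{t\in S}\sigma_t.
\]
Suppose that $F$ is symmetric, so that $\hat F(S)=F_l$ depends only on $l=|S|$. Applying Parseval in $\sigma$ and averaging over $\pi$, we get
\begin{equation}\label{eq:star}
\|F\star h\|_2^2\le\sum_{l\le k}F_l^2B^{-l}W_l(h)=\sum_{l\le k}\frac{W_l(F)W_l(h)}{\binom klB^l}.
\end{equation}
As $|\hat G(S)|\le1$, the map $h\mapsto G_0\star h$ is a contraction. The operator of $L_0$ is the tensor product of this map and its adjoint, which proves (P3).

Finally let $h$ be $\Delta$-flat and $J<l\le k$. Taking $\lambda=l/\Delta\le1$ in \eqref{eq:level} gives $W_l(h)\le(e^2\Delta/l)^l$. Also $\binom klB^l\ge(N/l)^l$. The ratio of the two is at most $(e^2\theta)^l\le n^{-2}$. By \eqref{eq:star}, $\|G_1\star h\|_2^2\le n^{-2}\|G_1\|_2^2\le n^{-1}$.
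\end{proof}

\section{Hard Input Distributions for the Bregman Cube}\label{sec:hard}

The directed instance already lives on the cube. To place the crossed instance there, represent a pattern $(\pi,\sigma)$ by the set $\{(t,\pi_t,\sigma_t):t\le k\}$ and an array $y$ by the set $\{(t,b,y_{t,b}):t\le k,\ b\le B\}$. Both are subsets of $[k]\times[B]\times\{\pm1\}$. On two copies of this ground set, represent the data point by $(u,\bar x)$ and the query by $(y,\bar z)$. The dimension is $4N$.

Let $\nu$ be the total number of $-1$ entries in $u\circ y$ and $z\circ x$. Then $|p\setminus q|=|u\setminus y|+|z\setminus x|=\nu$, and $|q|-|p|=2k(B-1)$. Therefore
\begin{equation}\label{eq:dist}
D(q,p)=2k(B-1)+(\mu+1)\nu.
\end{equation}

\begin{theorem}\label{thm:gap}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. If $d\ge101\ln n$ and $2\le K\le n^{0.01}$, then one of the two instances fits in dimension $d$ and satisfies, for some $R$:
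\begin{enumerate}
\item a planted pair has $D(q,p)\le R$ with probability at least $0.99$;
\item an independent pair has $D(q,p)\le cR$ with probability at most $1/(100n)$;
\item $\Delta\ge\delta_0K$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\eta=1/(30000B_0)$ and $\ell=\lfloor\eta K/\ln n\rfloor$. Since $K\ge2$,
\begin{equation}\label{eq:ell}
K(c-1)^2\le2\mu c\ln n,\qquad\text{and so}\qquad\ell(c-1)^2\le2\eta\mu c.
\end{equation}

\emph{Case $\ell<B_0$.} Use the directed instance with $\eps=\min\{1,\mu/c\}/500$ and $R=50\eps N$. A planted pair has $p\subseteq q$ and expected distance $\eps N/2$, so the first claim is Markov's inequality. Since $cR\le\mu N/10$, the event $D(q,p)\le cR$ forces $|p\setminus q|\le N/10$. For an independent pair, $|p\setminus q|$ is binomial with mean at least $N/5$. By Hoeffding's inequality it is at most $N/10$ with probability at most $e^{-N/50}\le n^{-2}$.

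If $c\le2\mu$, then $\eps\ge1/1000$ while $K<(B_0/\eta)\ln n$. If $c>2\mu$, then \eqref{eq:ell} gives $K\le8(\mu/c)\ln n=4000\eps\ln n$. In both cases $\Delta=\Omega(K)$.

\emph{Case $\ell\ge B_0$.} Use the crossed instance with
\[
B=\min\{\ell,\lceil B_0\mu\rceil\},\qquad\eps=\sqrt{B/\ell},\qquad R=2k(B-1)+(\mu+1)(1-\eps)k.
\]
Then $\ell\ln n\le N\le2\ell\ln n$. Hence $4N\le K\le\min\{d,n^{0.01}\}$ and $\Delta\ge\theta\eta K/2$.

A planted pair always has $\nu\le(1-\eps)k$, and so $D(q,p)\le R$. For an independent pair, $\nu$ counts the minus signs among $2k$ uniform signs, so
\[
\Pr[\nu\le(1-0.95\eps)k]\le e^{-0.9025\eps^2k}\le n^{-1.03}.
\]
Outside this event, \eqref{eq:dist} gives $D(q,p)>R+(\mu+1)\eps k/20$. It remains to check that
\begin{equation}\label{eq:gap}
(c-1)\bigl(2B+(\mu+1)(1-\eps)\bigr)\le\mu\eps/20.
\end{equation}
If $c\ge2$, then \eqref{eq:ell} gives $\ell(c-1)\le4\eta\mu$. Thus $B=\ell$ and $\eps=1$, and the left side of \eqref{eq:gap} is at most $8\eta\mu$.

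If $c<2$, then \eqref{eq:ell} gives $c-1\le2\sqrt{\eta\mu/\ell}$. Either $\eps=1$ or $B\ge B_0\mu\ge\mu+1$, so the bracket in \eqref{eq:gap} is at most $3B$. Using $B\le2B_0\mu$, the left side is at most $6\eps\sqrt{\eta\mu B}\le6\eps\mu\sqrt{2\eta B_0}\le\mu\eps/20$.
\end{proof}

\section{Shattering A Batch Of Queries}\label{sec:batch}

Fix either instance. Let $\bp=(p_1,\dots,p_n)$ and $\bq=(q_1,\dots,q_M)$ consist of independent copies of $p$ and $q$. A \emph{summary} is a function $\Pi(\bp,\bq)$ whose level sets are rectangles, that is, products of a set of values of $\bp$ and a set of values of $\bq$.

In the following theorem and its proof, $i\in[n]$ and $j\in[M]$ are uniform and independent of everything else, and $\E$ includes the average over them. Weighting by $L(p_i,q_j)$ amounts to planting the pair $(p_i,q_j)$.

\begin{theorem}\label{thm:batch}
Suppose that $\Delta':=\Delta/10^4\ge1$ and $M\ge n^{0.98}$. Let $\Pi$ be a summary with
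\[
H(\Pi\mid\bq)\le n\Delta'\qquad\text{and}\qquad H(\Pi\mid\bp)\le M\Delta'.
\]
Let each $\alpha_i\in\{0,1\}$ be a function of $(\Pi,p_i)$, and each $\beta_j\in\{0,1\}$ a function of $(\Pi,q_j)$. Then
\[
\E[\alpha_i\beta_jL(p_i,q_j)]\ \ge\ \E\beta_j-\sqrt{2\,\E(1-\alpha_i)}-\tfrac1{20}.
\]
\end{theorem}

We need two lemmas. The first shows that the low-degree kernel averages out, even after an adversary selects rows and columns.

\begin{lemma}\label{lem:low}
Let $M\ge n^{0.98}$, and let $\alpha_i,\beta_j\in\{0,1\}$ be arbitrary functions of $(\bp,\bq)$. For uniform $i$ and $j$,
\[
\E[\alpha_i\beta_jL_0(p_i,q_j)]\ge\E\beta_j-\sqrt{2\,\E(1-\alpha_i)}-0.01.
\]
\end{lemma}
\begin{proof}
For independent copies $\xi_1,\dots,\xi_s$ of a random vector $\xi$ in a finite-dimensional Hilbert space,
\begin{equation}\label{eq:hs}
\E\Bigl\|\frac1s\sum_t\xi_t\xi_t^*\Bigr\|\le\|\E\xi\xi^*\|+\sqrt{\E\|\xi\|^4/s}.
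\end{equation}
Indeed, the deviation from the mean has expected squared Hilbert-Schmidt norm at most $\E\|\xi\|^4/s$.

Give $[n]$ and $[M]$ their uniform probability measures. Let $A_0$ be the operator in (P3). Let $A_1$ and $A_2$ be the operators on $L^2([M])$ with kernels $L_0(p,q_j)$ and $L_0(p_i,q_j)$; they map to functions of $p$ and of $i$ respectively.

Apply \eqref{eq:hs} to the vectors $L_0(\cdot,q_j)$. Here the empirical average is $A_1A_1^*$ and its mean is $A_0A_0^*$. Then condition on $\bq$ and apply \eqref{eq:hs} to the vectors $(L_0(p_i,q_j))_{j\le M}$. Now the empirical average is $A_2^*A_2$ and its mean is $A_1^*A_1$. In both cases the overall mean of $\|\xi\|^4$ is at most $\|L_0\|_4^4$, by Jensen's inequality. By (P2) and (P3),
\[
\E\|A_2\|^2\le1+\|L_0\|_4^2\,(M^{-1/2}+n^{-1/2})\le2.
\]
Cauchy-Schwarz now gives $\E[(1-\alpha_i)\beta_jL_0(p_i,q_j)]\le\sqrt{2\,\E(1-\alpha_i)}$.

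By (P1) and independence, $\E|\frac1n\sum_{t}L_0(p_t,q_j)-1|\le\|L_0\|_2/\sqrt n\le0.01$. Hence $\E[\beta_jL_0(p_i,q_j)]\ge\E\beta_j-0.01$. Subtracting the previous bound proves the lemma.
\end{proof}

The second lemma concerns the crossed instance. By Lemma~\ref{lem:crossed}, $G_1\star h$ is small at a fresh pattern. It can be large at a pattern that was known when $h$ was chosen, but not at most members of a long list.

\begin{lemma}\label{lem:sample}
Let $\mathbf u=(u_1,\dots,u_s)$ be independent uniform patterns, with $s\ge n^{0.98}$. Let $h$ be a random $\Delta$-flat function on arrays, possibly dependent on $\mathbf u$, such that $\E[h(y)\mid\mathbf u]\le1$ for every fixed $y$. Then
\[
\frac1s\sum_{i=1}^s\E\min\{1,|(G_1\star h)(u_i)|\}\le4n^{-0.04}.
\]
\end{lemma}
\begin{proof}
Put $f=G_1\star h$ and $\tau=\lceil n^{0.89}\rceil$. Given $(h,\mathbf u)$, draw $\tau$ independent samples $Y=(y^1,\dots,y^\tau)$. Each equals the array $y$ with probability $2^{-N}h(y)$, and a symbol $\bot$ with the remaining probability. Set $G_1(u\circ\bot)=0$ and
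\[
\tilde f(u)=\frac1\tau\sum_tG_1(u\circ y^t).
\]
Let $u_0$ be a uniform pattern independent of everything else. For $0\le i\le s$, the value $\tilde f(u_i)$ is a conditionally unbiased estimate of $f(u_i)$. By the hypothesis on $h$,
\[
\E(\tilde f(u_i)-f(u_i))^2\le\frac1\tau\,\E\,\E_y[h(y)G_1(u_i\circ y)^2]\le\frac{\|G_1\|_2^2}\tau\le n^{-0.08}.
\]
By (I1), $\sum_{i\ge1}I(u_i;Y)\le H(Y)\le\tau N$. By (I2), the total variation distance between $(u_i,Y)$ and $(u_0,Y)$, averaged over $i\ge1$, is at most $\sqrt{\tau N/(2s)}\le n^{-0.04}$.

The function $\min\{1,|\cdot|\}$ is $1$-Lipschitz with values in $[0,1]$, and $\tilde f$ is determined by $Y$. So we may replace $f(u_i)$ by $\tilde f(u_i)$, then by $\tilde f(u_0)$, then by $f(u_0)$, at an average cost of at most $n^{-0.04}$ each time. Finally $\E|f(u_0)|\le n^{-1/2}$ by Lemma~\ref{lem:crossed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
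Write $p_i=(u_i,x_i)$ and $q_j=(y_j,z_j)$. For the directed instance take $x_i=p_i$ and $y_j=q_j$, with $u_i$ and $z_j$ constant. Let $\Gamma=(\Pi,\mathbf u,\mathbf z)$. The level sets of $\Gamma$ are rectangles, so $\mathbf x$ and $\mathbf y$ are independent given $\Gamma$.

\emph{Step 1: flat posteriors.} Since $\mathbf x$ is independent of $(\mathbf u,\bq)$, fact (I1) gives
\[
\sum_{t=1}^nI(x_t;\Gamma)\le I(\mathbf x;\Pi,\mathbf u,\bq)=I(\mathbf x;\Pi\mid\mathbf u,\bq)\le H(\Pi\mid\bq)\le n\Delta'.
\]
In the same way $\sum_{t=1}^MI(y_t;\Gamma)\le M\Delta'$. Let $g_i^*$ and $h_j^*$ be the densities of $x_i$ and $y_j$ given $\Gamma$, relative to their unconditional laws. Define
\[
\alpha'_i=\alpha_i\mathbf 1[g_i^*(x_i)\le e^\Delta],\qquad\beta'_j=\beta_j\mathbf 1[h_j^*(y_j)\le e^\Delta].
\]
The means of $\ln g_i^*(x_i)$ and $\ln h_j^*(y_j)$ are the averages of the mutual informations above. By (I3), each of the two indicators vanishes with probability at most $(\Delta'+1)/\Delta\le2\cdot10^{-4}$. Lemma~\ref{lem:low} therefore gives
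\begin{equation}\label{eq:step1}
\E[\alpha'_i\beta'_jL_0(p_i,q_j)]\ge\E\beta_j-\sqrt{2\,\E(1-\alpha_i)}-0.04.
\end{equation}
Given $\Gamma$, we can view $\alpha'_i$ as a function of $x_i$ and $\beta'_j$ as a function of $y_j$. The functions $g_i=\alpha'_ig_i^*$ and $h_j=\beta'_jh_j^*$ are $\Delta$-flat.

\emph{Step 2: the high degrees.} We claim that
\begin{equation}\label{eq:step2}
\E[\alpha'_i\beta'_j(L_0-L)(p_i,q_j)]\le0.01.
\end{equation}
For the directed instance, condition on $(\Gamma,i,j)$ and apply Lemma~\ref{lem:directed} to $g_i$ and $h_j$.

For the crossed instance put
\[
X=(G\star h_j)(u_i),\quad X_0=(G_0\star h_j)(u_i),\quad Y=(G\star g_i)(z_j),\quad Y_0=(G_0\star g_i)(z_j).
\]
By conditional independence, the left side of \eqref{eq:step2} equals $\E[X_0Y_0-XY]$. The variables $X_0$, $Y_0$ and $X_0Y_0$ are the conditional means, given $(\Gamma,i,j)$, of
\[
\beta'_jG_0(u_i\circ y_j),\qquad\alpha'_iG_0(z_j\circ x_i),\qquad\alpha'_i\beta'_jL_0(p_i,q_j).
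\]
So each has $L^2$ norm at most $n^{0.001}$.

For each fixed $j$ we have $\E[h_j(y)\mid\mathbf u]\le\E[h_j^*(y)\mid\mathbf u]=1$, because $\mathbf u$ is part of $\Gamma$ and is independent of $y_j$. Thus Lemma~\ref{lem:sample} applies to $h_j$ and $\mathbf u$. It applies to $g_i$ and $\mathbf z$ in the same way, since $M\ge n^{0.98}$. By Markov's inequality,
\[
|X-X_0|\le n^{-0.02}\quad\text{and}\quad|Y-Y_0|\le n^{-0.02}
\]
except on an event of probability at most $8n^{-0.02}$. When both bounds hold, $X_0Y_0-XY\le n^{-0.02}(|X_0|+|Y_0|+1)$. On the exceptional event we use $XY\ge0$ and Cauchy-Schwarz. Altogether
\[
\E[X_0Y_0-XY]\le3n^{-0.019}+n^{0.001}\sqrt{8n^{-0.02}}\le0.01,
\]
which proves \eqref{eq:step2}.

Since $L\ge0$, we have $\alpha_i\beta_jL\ge\alpha'_i\beta'_jL$. The theorem now follows from \eqref{eq:step1} and \eqref{eq:step2}.
\end{proof}

\section{From hypercontractivity to a lower bound}\label{sec:lower}

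\subsection{Adaptive data structures.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $K<10^4/\delta_0$, it suffices to prove $mw=\Omega(n)$. Arrange $2n$ distinct points of the cube in pairs, store a random member of each pair, and take $R=1/(2c)$. The table predicts each of $n$ independent bits with probability $2/3$. By (I1) and Fano's inequality, $mw\ge(1-H_2(1/3))n$.

Otherwise take the instance and radius of Theorem~\ref{thm:gap}, so that $\Delta'\ge\max\{1,\delta_0K/10^4\}$. Store $\bp$. An independent query is answered ``no'' with probability at least $0.99\cdot\frac23=0.66$. A query planted at a uniformly chosen $p_i$ is answered ``no'' with probability at most $0.34$. Fix the random bits so that the first probability exceeds the second by at least $0.32$. Let $\beta_j$ indicate that $q_j$ is answered ``no''. For every $M$,
\begin{equation}\label{eq:adv}
\E[\beta_jL(p_i,q_j)]\le\E\beta_j-0.32.
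\end{equation}
We compare this with Theorem~\ref{thm:batch}, taking all $\alpha_i=1$.

First let $M=n$ and let $\Pi$ be the entire table. Then $H(\Pi\mid\bp)=0$ and $H(\Pi\mid\bq)\le mw$, so \eqref{eq:adv} forces
\begin{equation}\label{eq:space}
mw>n\Delta'.
\end{equation}
If $r>\Delta'$, this gives $mw>n\Delta'e^{\Delta'/r-1}$ and we are done.

Now suppose that $r\le\Delta'$, and let $M=\lfloor n\Delta'/(rw)\rfloor$. Then $M\ge\lfloor n/w\rfloor\ge n^{0.98}$, and $Mr\le m$ by \eqref{eq:space}. Let $W$ be the set of all cells probed by $q_1,\dots,q_M$, and let $\Pi=(W,T|_W)$.

This $\Pi$ is a summary. Indeed, $\Pi=(W_0,T_0)$ if and only if two conditions hold. The first is that the table of $\bp$ has contents $T_0$ on $W_0$. The second is that the queries $\bq$, run against the contents $T_0$, never leave $W_0$ and together probe all of it. The first condition involves only $\bp$ and the second only $\bq$. Moreover $\beta_j$ is determined by $(\Pi,q_j)$.

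For fixed $\bq$, the value of $\Pi$ is determined by the sequence of at most $Mr$ words that are read. So $H(\Pi\mid\bq)\le Mrw\le n\Delta'$. By \eqref{eq:adv}, the other entropy hypothesis of Theorem~\ref{thm:batch} must fail. For fixed $\bp$, the value of $\Pi$ is determined by $W$, and hence
\begin{equation}\label{eq:count}
M\Delta'<H(\Pi\mid\bp)\le\ln\sum_{t\le Mr}\binom mt\le Mr\ln\frac{em}{Mr}.
\end{equation}
Therefore $mw>Mrw\,e^{\Delta'/r-1}\ge\frac1{2e}\,n\Delta'e^{\Delta'/r}$.
\end{proof}

\subsection{Non-adaptive structures that return the point.}

In the model of~\cite{AV} we obtain the new exponent together with the leading factor $d$ of \eqref{eq:AV}.

\begin{theorem}\label{thm:report}
Assume the hypotheses of Theorem~\ref{thm:main}, and allow points in the whole domain of $D$. Suppose that an $(m,r,w)$ structure outputs the coordinates of a $c$-approximate nearest neighbor with probability at least $2/3$, and that its probe locations depend only on the query and the random bits. Then $mw\ge\delta\,nd\,e^{\delta K/r}$.
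\end{theorem}
\begin{proof}
Reserve $d'=\lfloor d/2\rfloor$ coordinates, and use the Bregman cube on the others. This changes $K$ by at most a factor of $2$. In the reserved coordinates every query is $(a,\dots,a)$, and each data point has an independent uniform \emph{tag} in $\{a,a'\}^{d'}$. The cube is finite, so we can take $a'\ne a$ close enough to $a$ that a point which is the only valid answer before tagging remains so afterwards.

Store $n$ distinct cube points with their tags, and query these points. Each tag is recovered with probability $2/3$, so (I1) and Fano's inequality give $mw\ge n(\frac23d'-1)\ge nd'/2$. As in the last proof, we may now assume that Theorem~\ref{thm:gap} supplies an instance with $1\le r\le\Delta'$. Note that $\Delta'\le d'$.

For a query planted at $p_i$, that point is the only valid answer with probability at least $0.98$. Fix the random bits so that its tag is output with probability at least $0.65$. Let $M=\lfloor nd'/(1000rw)\rfloor$, so that $M\ge n^{0.98}$ and $Mr\le m$. The set $W$ of probed cells now depends only on $\bq$.

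Fix $(\bp,W)$, leaving the tags random. Call $i$ \emph{exposed} if $T|_W$ has at least $d'/10$ bits of information about the $i$-th tag. By (I1), at most $n/100$ indices are exposed. The tags are independent of $(\bp,\bq,i,j)$ even when $(p_i,q_j)$ is planted. Conditioned on these variables, Fano's inequality shows that an unexposed tag is output with probability at most $0.1+1/d'\le0.15$. So the planted index is exposed with probability at least $1/2$. If $\alpha_i$ indicates that $i$ is not exposed, then $\E[\alpha_iL(p_i,q_j)]\le1/2$.

Let $\Pi$ consist of $W$ and the set of exposed indices. This is a summary, and $H(\Pi\mid\bq)\le n\le n\Delta'$. If also $H(\Pi\mid\bp)\le M\Delta'$, then Theorem~\ref{thm:batch} with $\beta_j=1$ would give $\E[\alpha_iL(p_i,q_j)]\ge1-\sqrt{0.02}-0.05>1/2$. Hence \eqref{eq:count} holds, and $mw>Mrw\,e^{\Delta'/r-1}=\Omega(nd\,e^{\Delta'/r})$.
\end{proof}

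\section{Classical problems and matching upper bounds.}

\subsection{A lower bound for Partial Match.}

In Partial Match the data lie in $\{0,1\}^d$, and a query in $\{0,1,*\}^d$ asks whether some data point agrees with it outside the stars. Replacing the ones of $q\in\{0,1\}^d$ by stars asks whether some $p$ satisfies $p\subseteq q$.

\begin{proof}[Proof of Corollary~\ref{cor:pm}]
Take $c=2$ and $\mu=d$ in Theorem~\ref{thm:gap}, so that $K=d$. If the crossed instance is chosen, then $B=\ell$ and $\eps=1$. In either instance a planted pair always has $p\subseteq q$. The tail bounds in the proof of Theorem~\ref{thm:gap} show that an independent pair has $p\subseteq q$ with probability at most $1/(100n)$. So a structure for Partial Match satisfies \eqref{eq:adv}, and the rest of the proof of Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Upper bounds.}\label{sec:upper}

We work with the Kullback-Leibler divergence $D(x,y)=\sum_j(x_j\ln(x_j/y_j)-x_j+y_j)$ on $[\lambda,1]^d$, where $0<\lambda<1$. Let $c>1$ and $R>0$, and put
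\[
\kappa=2+\ln\frac1\lambda,\qquad A=\frac{32\,\kappa c\ln n}{(c-1)^2}.
\]

\begin{lemma}\label{lem:filter}
There is a random assignment, to each point $x$, of an element $\key(x)\in\mathbb N^d$ and a set $\lst(x)\subseteq\mathbb N^d$, such that $\E|\lst(x)|\le e^{20A+22}$ and the following holds. The probability that $\key(x)\in\lst(y)$ is at least $0.9$ if $D(x,y)\le R$, and at most $2/n^2$ if $D(x,y)>cR$.
\end{lemma}
\begin{proof}
Let $t=A/R$, and let $P_x$ be the law of independent Poisson variables with means $tx_j$. Give each $\omega\in\mathbb N^d$ an independent exponential variable $\xi_\omega$ of mean $1$. With $V=\min\{20(A+1),(c+1)A/2\}$, define
\[
\key(x)=\operatorname*{argmin}_\omega\frac{\xi_\omega}{P_x(\omega)},\qquad\lst(y)=\{\omega:\xi_\omega\le e^{V+2}P_y(\omega)\}.
\]
The expected size of a list is at most $e^{V+2}$. The key has law $P_x$. The minimum value $\xi$ is exponential with mean $1$ and independent of the key. Let $Z$ be the value of $\ln(P_x/P_y)$ at the key. Then $\key(x)\in\lst(y)$ if and only if $\xi\le e^{V+2-Z}$.

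Let $\psi(v)=e^{-v}-1+v$ and $v_j=\ln(x_j/y_j)$, so that $D:=D(x,y)=\sum_jx_j\psi(v_j)$. For $|v|\le\ln(1/\lambda)$ and $0\le s\le1$ we have
\[
v^2\le\kappa\psi(v),\qquad\psi(sv)\le s^2\kappa\psi(v).
\]
For $v\le0$ these follow from the power series of $\psi$. For $v>0$ they follow from $v^2/(2+v)\le\psi(v)\le v^2/2$. Since $Z=\sum_j(\omega_jv_j-t(x_j-y_j))$ with $\omega\sim P_x$, we get $\E Z=tD$ and
\[
\operatorname{Var}Z=t\sum_jx_jv_j^2\le\kappa tD,\qquad\ln\E e^{-sZ}=t\sum_jx_j\bigl(\psi(sv_j)-s\psi(v_j)\bigr)\le-s(1-s\kappa)tD.
\]

Suppose that $D\le R$. By (I3), $\Pr[Z>20(A+1)]\le1/20$. By Chebyshev's inequality, $\Pr[Z>(c+1)A/2]\le1/(8\ln n)$. Also $\Pr[\xi>e^2]<0.001$. These sum to less than $0.1$.

Suppose that $D>cR$, and take $s=(c-1)/(4c\kappa)\le1/8$. The probability in question is at most
\[
\E\min\{1,e^{V+2-Z}\}\le\E e^{s(V+2-Z)}\le e^{2s}e^{-s(c-1)A/4}\le2/n^2.\qedhere
\]
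\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $K=d$, store all the answers for (a), and store the data set for (b). So assume that $K<d$, and in particular that $c>1$. Nonzero distances on the cube are at least $1$, so we may assume $R>0$.

The pair $(1,\lambda)$ has Kullback-Leibler asymmetry
\[
\mu(\lambda)=\frac{\ln(1/\lambda)-1+\lambda}{1-\lambda-\lambda\ln(1/\lambda)}\ \ge\ \ln\frac1\lambda-1.
\]
This function is continuous, with limit $1$ as $\lambda\to1$ and $\infty$ as $\lambda\to0$. So every Bregman cube with $\mu>1$ is, up to scale, the vertex set of a box with $\kappa\le4\mu$. For this box $A=O(K)$. The cube with $\mu=1$ reduces to the one with $\mu'=\min\{2,\sqrt c\}$, radius $\mu'R$ and factor $c/\mu'$, which changes $K$ by a constant factor.

Let $m=\lceil10ne^{20A+22}\rceil$, and let $f:\mathbb N^d\to[m]$ be a uniformly random function.

For (a), take $m$ bits, and set bit $f(\omega)$ for every $\omega$ in the list of some data point. The query returns bit $f(\key(q))$. A false ``no'' has probability at most $0.1$, and a false ``yes'' has probability at most $2/n+0.1$.

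For (b), use $D(q,p)=D(\bar p,\bar q)$. Store the set of values $f(\key(\bar p))$ over the data points $p$, which takes $O(n\log(em/n))=O(nK)$ bits. The query answers ``yes'' if this set meets $f(\lst(\bar q))$. The error bounds are the same.
\end{proof}

The construction for (a) does not use the cube. It gives one probe and $O(n^{1+O(\mu c/(c-1)^2)})$ bits on all of $[\lambda,1]^d$, with $\mu=\mu(\lambda)$.

\subsection{Comparisons and comments on the behavior of the lower bounds with $\mu$.}\label{sec:compare}

Theorem~\ref{thm:main} can be written as $r\ge\delta K/\ln\frac{mw}{\delta nK}$. We note four cases.
\begin{itemize}
\item Let $c>1$ be constant and $d\ge C\mu\ln n$. Then $n\,\mathrm{polylog}\,n$ bits force $\Omega(\mu\log n/\log\log n)$ probes, and $O(\mu n\log n)$ bits force $\Omega(\mu\log n)$.
\item Let $\mu=1$, let $c$ be constant and let $d=\lceil C\ln n\rceil$. Linear space forces $\Omega(\log n)$ probes. The Monte Carlo bound of~\cite{PTW08,PTW10} is $\Omega(\log n/\log\log n)$.
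\item Let $\mu=1$, $c=1+\eps\le2$ and $d\ge C\eps^{-2}\ln n$. Then $n\,\mathrm{polylog}\,n$ bits force $\Omega(\eps^{-2}\log n/\log\log n)$ probes. This is the product of the bounds $\Omega(\eps^{-2})$ from~\cite{AIP} and $\Omega(\log n/\log\log n)$ from~\cite{PTW10}.
\item Once $\mu\ge cd/\ln n$ we have $K=d$, and the bound equals the one for Partial Match.
\end{itemize}

\section{Open Questions}

We have determined the space at the two ends of the tradeoff, but not in between. In the spirit of a conjecture of~\cite{PTW10}, one may ask whether $ne^{\Omega(K)}$ bits remain necessary for polylogarithmic $r$ when $K=\Theta(\log n)$. We do not prove this. Our argument stops at $r\approx K$, where the probed cells can identify the queries. A proof would give a superlogarithmic static lower bound with polynomially many queries, which is open for every explicit problem~\cite{GGKS}. It also remains open which divergences other than Kullback-Leibler admit the one-probe upper bound on their whole domain, and how far the condition $K,w\le n^{1/100}$ can be relaxed.

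\begin{thebibliography}{99}
\small
\bibitem{AAFM} A. Abdelkader, S. Arya, G. D. da Fonseca and D. M. Mount. Approximate nearest neighbor searching with non-Euclidean and weighted distances. arXiv:2306.15621.
\bibitem{AMV} A. Abdullah, J. Moeller and S. Venkatasubramanian. Approximate Bregman near neighbors in sublinear time: beyond the triangle inequality. SoCG 2012. arXiv:1108.0835.
\bibitem{AV} A. Abdullah and S. Venkatasubramanian. A directed isoperimetric inequality with application to Bregman near neighbor lower bounds. STOC 2015. arXiv:1404.1191.
\bibitem{ABGM} D. Ahlberg, E. Broman, S. Griffiths and R. Morris. Noise sensitivity in continuum percolation. \emph{Israel J. Math.}, 2014.
\bibitem{AIP} A. Andoni, P. Indyk and M. P\u{a}tra\c{s}cu. On the optimality of the dimensionality reduction method. FOCS 2006.
\bibitem{ALRW} A. Andoni, T. Laarhoven, I. Razenshteyn and E. Waingarten. Optimal hashing-based time-space trade-offs for approximate near neighbors. SODA 2017. arXiv:1608.03580.
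\bibitem{BR} M. Braverman and A. Rao. Information equals amortized communication. FOCS 2011.
\bibitem{GGKS} K. Gajulapalli, A. Golovnev, S. King and S. Saraogi. Online orthogonal vectors revisited. arXiv:2605.04798, 2026.
\bibitem{IM} P. Indyk and R. Motwani. Approximate nearest neighbors: towards removing the curse of dimensionality. STOC 1998.
\bibitem{IW} P. Indyk and T. Wagner. Approximate nearest neighbors in limited space. COLT 2018. arXiv:1807.00112.
\bibitem{KWB} D. Kunisky, A. S. Wein and A. S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636.
\bibitem{KOR} E. Kushilevitz, R. Ostrovsky and Y. Rabani. Efficient search for approximate nearest neighbor in high dimensional spaces. \emph{SIAM J. Comput.}, 2000.
\bibitem{L} K. G. Larsen. Higher cell probe lower bounds for evaluating polynomials. FOCS 2012.
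\bibitem{LA} C. T. Li and V. Anantharam. A unified framework for one-shot achievability via the Poisson matching lemma. \emph{IEEE Trans. Inform. Theory}, 2021.
\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{PTW08} R. Panigrahy, K. Talwar and U. Wieder. A geometric approach to lower bounds for approximate near-neighbor search and partial match. FOCS 2008.
\bibitem{PTW10} R. Panigrahy, K. Talwar and U. Wieder. Lower bounds on near neighbor search via metric expansion. FOCS 2010. arXiv:1005.0418.
\bibitem{P} M. P\u{a}tra\c{s}cu. Unifying the landscape of cell-probe lower bounds. \emph{SIAM J. Comput.}, 2011. arXiv:1010.3783.
\bibitem{PT} M. P\u{a}tra\c{s}cu and M. Thorup. Higher lower bounds for near-neighbor and further rich problems. FOCS 2006.
\bibitem{Pi} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, 1980--81.
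\bibitem{WY} Y. Wang and Y. Yin. Certificates in data structures. ICALP 2014. arXiv:1404.5743.
\bibitem{Y} Y. Yin. Simple average-case lower bounds for approximate near-neighbor from isoperimetric inequalities. ICALP 2016. arXiv:1602.05391.
\end{thebibliography}

\end{document}
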